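\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Acal}{\mathcal A}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Poisson--Dirichlet partitions in the interacting Bose gas]{Poisson--Dirichlet partitions in the interacting Bose gas at arbitrary coupling}
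\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the random partition of the particle number into Feynman cycles for the interacting Bose gas in dimension $d\ge3$. The pair potential is any bounded superstable function of finite range, and the chemical potential is any positive number. At all sufficiently low temperatures we prove that macroscopic cycles occur in the thermodynamic limit, that their relative lengths converge to the Poisson--Dirichlet law with parameter one, and that cycles of intermediate length carry no mass. The fraction of particles in macroscopic cycles tends to one as the temperature tends to zero. Neither the density nor the potential has to be small, and the potential may have an attractive part.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the scaling limit of the random partition generated by a Bose gas with a genuine pair interaction.

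\subsection{Cycle partitions}

Feynman \cite{F53} represented a gas of $N$ bosons by $N$ interacting Brownian paths, joined into cycles by a permutation, and proposed cycles of diverging length as the mark of the low temperature phase. The cycle lengths form a random partition of $N$. For the ideal gas its weights are multiplicative in the sense of Vershik \cite{V96}. Above the critical density the long cycles are then macroscopic \cite{S02}, and their lengths follow the Poisson--Dirichlet law $\mathrm{PD}(1)$, the limit law for a uniform random permutation; see \cite{BU11,EP19,KVZ,Sun}.

Adams and Dickson \cite{AD} replace the interaction by functions of the cycle counts, of mean field and of Huang--Yang--Luttinger type. They compute an order parameter, the limiting density of particles in cycles of diverging length. A related model is treated in \cite{DV}. These models are substitutes for the true gas, in which the weight of a partition depends on how the cycles lie in space.

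For the true gas it is conjectured that at low temperature in $d\ge3$ this order parameter is positive, that it is carried by macroscopic cycles only, and that their lengths are again Poisson--Dirichlet; see \cite[Sections 2.1 and 3]{U17}, which builds on \cite{GUW}. Variational formulas for the free energy are known \cite{ACK,K26}. Arguments for infinite cycles are proposed in the preprints \cite{S17,S24}, while \cite{K26} lists their existence as open. Macroscopic loops were obtained in \cite{QT} for a reflection positive lattice modification of the gas, and infinite cycles in \cite{ES} for the interchange process in $d\ge5$. The recent preprints \cite{OA1,OA2} address the companion question of Bose--Einstein condensation for dilute gases.

We prove the three conjectured statements for the continuum gas, with no assumption of diluteness or weak coupling.

\subsection{Model}

Let $d\ge3$, and let $V\colon\R^d\to\R$ be even, measurable, bounded and compactly supported. We assume that $V$ is \emph{superstable}: for some $a>0$, $b\ge0$ and all $x_1,\dots,x_n\in\R^d$,
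\begin{equation}\label{superstable}
\sum_{i\ne j}V(x_i-x_j)\ge a\,\#\{(i,j)\colon|x_i-x_j|\le1\}-bn .
\end{equation}
This holds if $V\ge0$ and $V$ is bounded away from zero near the origin. It also allows attractive wells around a strong enough core. By periodic extension, \eqref{superstable} holds on the torus $\Lambda=(\R/L\mathbb Z)^d$ for large $L$.

Let $W^\beta_{x,y}$ be the unnormalised Brownian bridge measure on $\Lambda$ with generator $\Delta$ and duration $\beta$. The grand canonical gas is the probability measure
\begin{equation}\label{FK}
\P=\frac1Z\sum_{N\ge0}\frac{\e^{\beta\mu N}}{N!}\sum_{\sigma\in\mathfrak S_N}\int_{\Lambda^N}\d x\,
\bigotimes_{i=1}^NW^\beta_{x_i,x_{\sigma(i)}}(\d\omega_i)\,
\e^{-\sum_{i<j}\int_0^\beta V(\omega_i(t)-\omega_j(t))\,\d t}.
\end{equation}
By the Feynman--Kac formula \cite{G71}, $Z=\Tr\e^{-\beta H}$ on the bosonic Fock space, where
$$H=\sum_i(-\Delta_i-\mu)+\sum_{i<j}V(x_i-x_j).$$
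We call the $x_i$ \emph{particles} and the $\omega_i$ \emph{legs}. Let $\ell_1\ge\ell_2\ge\cdots$ be the cycle lengths of $\sigma$. The \emph{empirical cycle count} is $\lambda_j=L^{-d}\#\{i\colon\ell_i=j\}$, $j\in\N$.

\subsection{Organisation and summary of the paper}

Section~\ref{sec-result} states the limit theorem, and Section~\ref{sec-net} states the structural results behind it. Their proofs are in Sections~\ref{sec-proofmain} and~\ref{sec-proofnet}. Appendix~\ref{app-boxes} contains a deterministic multi-scale lemma, and Appendix~\ref{app-gas} contains the estimates for the gas.

After a suitable conditioning, the gas becomes a directed graph whose strands are weakly stirred at each vertex. We fix a small set of roots and remove all cycles that avoid it. On what remains, a determinant identity shows that the hitting probabilities of the cycles are \emph{exactly} those of a Markov chain. The main task is to prove that the removed cycles do not cut the graph apart. If they did, many of their legs would repeatedly touch the well connected part without being absorbed, and the identity shows this to be unlikely. Once the graph is known to be well connected, the same identity shows that long cycles meet each other in proportion to their lengths. This gives invariance under a uniform transposition, and hence the Poisson--Dirichlet law.

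Several ingredients have antecedents. The determinant identity is a relative of the BEST theorem \cite{BEST}, and exterior powers of random permutations are used in \cite{AK,HPS}. The counting of embedded binary trees follows \cite{R15}. The role of transpositions comes from the split-merge picture \cite{Sch05,GUW}. Appendix~\ref{app-gas} uses the energy-entropy inequality \cite{FV}, exponential weights as in \cite{D89}, and a form of Cohen's inequality \cite{C88}.

\section{The limit theorem}\label{sec-result}

Fix any sequence $k_L\to\infty$ with $k_L=o(L^d)$, and define the density of particles in long cycles,
$$\Delta_L=\sum_{j>k_L}j\lambda_j .$$

\begin{theorem}[\textbf{Cycle partition at low temperature}]\label{THM}
Let $d\ge3$, let $V$ be as above and let $\mu>0$. There are $\beta_0,c,C\in(0,\infty)$, depending only on $d,V,\mu$, such that the following holds for every $\beta\ge\beta_0$.
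\begin{enumerate}[(a)]
\item Cycles of intermediate length carry no mass:
$$\lim_{k\to\infty,\ \eps\downarrow0}\ \limsup_{L\to\infty}\ \E\Big[\sum_{k<j\le\eps L^d}j\lambda_j\Big]=0 .$$
\item We have $\lim_{\delta\downarrow0}\liminf_{L\to\infty}\P(\delta\le\Delta_L\le1/\delta)=1$. As $L\to\infty$, the sequence
$$\Big(\frac{\ell_1}{L^d\Delta_L},\frac{\ell_2}{L^d\Delta_L},\dots\Big)$$
converges in law to $\mathrm{PD}(1)$ and is asymptotically independent of $\Delta_L$.
\item Nearly all particles belong to macroscopic cycles:
$$\liminf_{L\to\infty}\E\big[N/L^d\big]\ge c,\qquad\limsup_{L\to\infty}\E\big[N/L^d-\Delta_L\big]\le\frac C{\log\beta}.$$
\end{enumerate}
\end{theorem}

\begin{remark}[\textbf{Conclusion}]
By (a) and (c), the order parameter of \cite{AD}, evaluated for the true gas along any convergent subsequence, is positive and equals the expected density of particles in macroscopic cycles. No knowledge of the phase of the gas is needed.

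The conjecture in \cite{U17} also predicts that $\Delta_L$ converges to a constant. We do not prove this, since our hypotheses do not exclude coexisting phases. We make no claim about off-diagonal long-range order, which is not expected to follow from long cycles in a crystal \cite{U06}. Hard cores are not covered.\hfill$\diamond$
\end{remark}

\section{Networks, roots and connectivity}\label{sec-net}

From now on $\beta$ is large, and $L$ is large given $\beta$. Constants $c,C$ depend only on $d,V,\mu$, and further dependence is shown by subscripts. We write $X\lesssim Y$ if $X\le\beta^{o(1)}Y$ as $\beta\to\infty$, uniformly in $L$. Distances and diameters refer to the maximum norm. A family of counts $X_k=X_k(L)$ is \emph{negligible} if $\lim_{k\to\infty}\limsup_{L\to\infty}L^{-d}\E X_k=0$.

\subsection{The network representation}

Let $K=K(d)$ be the integer of Appendix~\ref{app-boxes}, and fix $\alpha\in(\frac1d,\frac2{d+2})$. Choose $J,\rho\in\N$ such that
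$$R=LK^{-J}\in[\beta^{3/4},K\beta^{3/4}),\qquad r=R/\rho\in[(\log\beta)^\alpha,2(\log\beta)^\alpha].$$
Thus
\begin{equation}\label{scales}
r^{1+d/2}\ll\log\beta\ll r^d .
\end{equation}
Put $q=2d+2$, $\eps_0=1/(10q)$, $s=r^{1-d/2}$ and $k_0=22(d+3)$. Let $m$ be the largest multiple of $q$ with $m\le\beta-3$.

For $t=0,\dots,m-1$, \emph{layer} $t$ is the tiling of $\Lambda$ by cubes of side $r$, shifted by $(tr/q)(1,\dots,1)$. Its cubes are called \emph{sites}, and a site is located at its centre. Two sites in consecutive layers form an \emph{edge} if they overlap.

A leg is a \emph{member} of a site in layer $t$ if during $[t,t+s]$ it stays inside the site at distance at least $\eps_0r$ from the boundary, and at times $t$ and $t+s$ this distance is at least $2\eps_0r$. A site is \emph{active} if the number of legs in it, averaged over $[t,t+s]$, is at most $D=C_0r^d$. The constant $C_0$ is fixed in Section~\ref{sec-regular}.

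Erase the pieces over $[t,t+s]$ of all members of all active sites. The cycles break into stretches, which we call \emph{wires}. A wire $e$ runs from an active site $e^-$, its \emph{tail}, to an active site $e^+$, its \emph{head}, and it carries $\len(e)\ge0$ particles. We obtain a directed graph, the \emph{network}, whose vertices are the active sites. At each vertex the in-degree equals the out-degree and is at most $D$. The erased pieces define a permutation $\pi$ of the wires, which restricts at each vertex $v$ to a bijection $\pi_v$ from in-wires to out-wires. A wire with $\len(e)=0$ whose ends form an edge is a \emph{bond} on that edge.

\emph{Stirring} of a finite set for time $\eta$ means that each pair of its elements is transposed at the times in $[0,\eta]$ of an independent Poisson process of rate one.

\begin{prop}[\textbf{Network representation}]\label{P:rep}
There is $\eta>0$ with $\eta^{-1}\lesssim1$ and $\eta D^2\le1$, and on an enlarged probability space there is a $\sigma$-field $\Gcal$, with the following properties.
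\begin{enumerate}[(a)]
\item $\Gcal$ determines the network, the lengths, and bijections $g_v$ from in-wires to out-wires. Given $\Gcal$, the map $\pi_v$ is $g_v$ followed by stirring of the out-wires for time $\eta$, independently for all $v$.
\item $\Gcal$ also specifies, at some vertices, one \emph{marked} pair of in-wires. Composing $\pi$ on the right with the transposition of the marked pair at a given site preserves the joint law of the network, the lengths, the marks and $\pi$.
\item Given the network, $(g_v)$ and $\pi$, the marks are independent, and each pair is marked with probability at least $c_\beta>0$.
\end{enumerate}
\end{prop}

Tile $\Lambda$ by cubes of side $R$, called \emph{cells}, and group these into nested \emph{$j$-boxes} of side $K^jR$, $0\le j\le J$. For a cell $B$, let $nB$ be the concentric cube of side $nR$, and put $\Omega(B)=100dB$. We call $B$ \emph{regular} if
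\begin{enumerate}[(R1)]
\item every leg that meets $\Omega(B)$ has diameter at most $R$;
\item every such leg contains at least $m/(2q)$ bonds;
\item every edge in $\Omega(B)$ carries at least $3k_0$ bonds.
\end{enumerate}
A set of cells is \emph{thin} if it has at most $2^j$ elements in each $j$-box, for all $j$.

\begin{prop}[\textbf{Regular cells}]\label{P:reg}
For every thin set $\Acal$, the probability that no cell of $\Acal$ is regular is at most $\beta^{-|\Acal|}$.
\end{prop}

\subsection{Roots and strands}

Condition on $\Gcal$ and declare some vertices to be \emph{roots}. We may also \emph{cut} a wire, that is, insert a root of degree one into it. Cycles of $\pi$ that avoid the roots are called \emph{loops}. The other cycles decompose at the roots into \emph{strands}.

Suppose that we reveal all loops, and then, adaptively, some strands or initial segments of strands. Revealing a trajectory always includes its jumps during the stirrings. Remove the revealed wires, except for the last wire of each unfinished segment, which we regard as starting at a root. We call the result a \emph{residual network}.

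For a function $\varphi$ on the wires, $\varphi(b)$ denotes its sum over a set $b$ of wires.

\begin{lemma}[\textbf{Residual networks}]\label{L:res}
Given the revealed information, a residual network is distributed as in Proposition~\ref{P:rep}(a), with new bijections $g_v$, conditioned to have no loops. Let $P(e,e')$ be the probability that $\pi e=e'$ before this conditioning, with $P(e,\cdot)=0$ if $e^+$ is a root. Then $I-P$ is invertible and the following holds.
\begin{enumerate}[(a)]
\item For a set $A$ of roots, the conditional probability $h(e)$ that the strand through $e$ ends in $A$ solves $(I-P)h=\1\{e^+\in A\}$.
\item For every $\varphi$, the conditional expectation of $\sum_b\varphi(b)^2$, summed over the strands $b$, is at most $2\langle\varphi,(I-P)^{-1}\varphi\rangle$.
\item If $e^+=(e')^-$ is not a root, then $P(e,e')\ge\eta/2$. For a function $u$ on the wires, let $f(v)$ be its mean over the out-wires of $v$, with $f=0$ at roots and at sites without wires. Then
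\begin{equation}\label{energy}
\sum_e\big[(u(e)-f(e^+))^2+(u(e)-f(e^-))^2\big]\le\frac4\eta\,\langle u,(I-P)u\rangle .
\end{equation}
\end{enumerate}
\end{lemma}

\subsection{Connectivity}

Put $j_0=\lceil2\log_2J\rceil$ and fix a $j_0$-box $B_*$. Let $Q$ be the set of vertices within distance $4R$ of $B_*$. Unless stated otherwise, the roots are $Q$. There are then at most $C_\beta(\log L)^C$ strands. Let $\Gamma_Q$ be the set of their wires. A set $\Gamma$ of wires is \emph{admissible} if it is $\Gamma_Q$, or $\Gamma_Q$ with one strand removed.

Given an admissible $\Gamma$, an edge is \emph{blocked} if it carries at least $2k_0$ bonds outside $\Gamma$. A cell $B$ is \emph{good} if it is regular and no edge in $7B$ is blocked. Every edge in $7B$ then carries more than $k_0$ bonds of $\Gamma$.

For $1\le j\le j_0$, a $j$-box is good if at most one of its $K^d$ children is bad. For $j>j_0$, it is good if no child is bad. A bad box is \emph{maximal} if all larger boxes containing it are good. A cell $B$ is \emph{anchored} if $B_*$ and all boxes containing $B$, including $B$ itself, are good. The sites that meet $5B$ are then called anchored as well.

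\begin{prop}[\textbf{Bad boxes are rare}]\label{P:peierls}
With probability tending to one as $L\to\infty$, the boxes $B_*$ and $\Lambda$ are good for all admissible $\Gamma$. The probability that this holds and that a given $j$-box is maximal bad for some admissible $\Gamma$ is at most $\beta^{-c2^j}$.
\end{prop}

We also need a notion that depends only on a set $\Gamma$ of wires, admissible or not. Repeat the definition of anchored sites, now calling a cell $B$ good if every edge in $7B$ carries an uncut bond of $\Gamma$. Let $E_k(\Gamma)$ be the set of wires of $\Gamma$ whose head is joined to such a site by at most $k$ wires of $\Gamma$. If $\Gamma$ contains an admissible set, then every site anchored for that set is anchored in this weaker sense.

\begin{cor}[\textbf{Strands are spread out}]\label{C:IR}
There is $\gamma=\gamma(d)\in(0,\frac12)$ with the following property. Let $\Gamma$ be a residual network without unfinished segments, whose roots include $Q$. Let $\varphi$ be determined by the revealed information, with $|\varphi|\le1$ and support $U\subset E_k(\Gamma)$. Then the conditional expectation of $\sum_b\varphi(b)^2$ is at most
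$$C_{\beta,k}\big(|U|^{2-2\gamma}+4^{-j_0}\varphi(U)^2\big).$$
\end{cor}

Call a wire $e$ \emph{$k$-nice} if, for every admissible $\Gamma$, one of $\pi e,\dots,\pi^ke$ has an anchored head.

\begin{cor}\label{C:nice}
\begin{enumerate}[(a)]
\item The number of wires that lie on cycles with more than $k$ wires and are not $k$-nice is negligible.
\item The number of particles on wires with $\len>k$, or on cycles of length greater than $k$ without vertices, is negligible.
\item Let $Y$ be the number of vertices outside $Q$ with in-wires on two different strands. Then $\lim_{\delta\downarrow0}\limsup_{L\to\infty}\P(Y<\delta L^d)=0$.
\end{enumerate}
\end{cor}

\section{Proof of the limit theorem}\label{sec-proofmain}

Here $\beta$ is fixed. The network has at most $C_\beta L^d$ wires. By Lemma~\ref{L:exp}, $N/L^d$ has bounded moments of all orders. Let $M=\len(\Gamma_Q)$ be the number of particles on strands. Cycles without vertices count as loops.

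\subsection{Loops are short}

\begin{lemma}\label{L:short}
The number of particles on loops of length greater than $t$ is negligible as $t\to\infty$.
\end{lemma}

\begin{proof}
By Corollary~\ref{C:nice}(b), it suffices to show that the number of wires on \emph{long loops}, meaning loops with more than $3t$ wires, is negligible. Fix $k<k'<t/8$. A wire on a long loop is \emph{useful} if it is $k'$-nice and its head is anchored for $\Gamma_Q$. A wire $x$ on a long loop is \emph{rich} if at least $t/(4k)$ of $\pi x,\dots,\pi^tx$ are useful.

Suppose that at most $t/4$ of these $t$ wires fail to be $k$-nice. Then at least $t/(2k)$ of them have anchored heads. If also at most $t/(4k)$ fail to be $k'$-nice, then $x$ is rich. So the number of wires on long loops that are not rich is at most $4X_k+4kX_{k'}$, where $X_k$ is the count in Corollary~\ref{C:nice}(a). This is small if $k$ and then $k'$ are large.

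It remains to bound the probability, given $\Gcal$, that a fixed wire $x$ is rich. Let $e=\pi^ix$, $1\le i\le t$, be useful. Its head has an in-wire $e'$ on some strand $b$. Put $\pi'=\pi\circ(e\,e')$ and $y=\pi e$.

In $\pi'$, cut $x$ and reveal all loops and the strand $a$ starting from $x$. The residual network $\Gamma'$ contains $\Gamma_Q\setminus b$ and the part of the old loop from $y$ to $x$. Since $e$ was $k'$-nice, $y\in E_{k'}(\Gamma')$. Hence $y$ belongs to
$$U=\{y'\in E_{k'}(\Gamma')\colon (y')^-\text{ is one of the first }t+1\text{ vertices on }a\}.$$
This set is determined by the revealed information, and $|U|\le D(t+1)$. Moreover, $y$ lies on the strand $b_x$ of $\pi'$ that ends at $x$.

The map $(\pi,i)\mapsto(\pi',y)$ is at most $D$-to-one. Also $\P(\pi|\Gcal)\le C_\beta\P(\pi'|\Gcal)$, because stirring gives positive probability to every permutation. Corollary~\ref{C:IR} with $\varphi=\1_U$ therefore yields
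$$\frac t{4k}\,\P(x\text{ is rich}\,|\,\Gcal)\le C_\beta\,\E\big[|U\cap b_x|\,\big|\,\Gcal\big]\le C_{\beta,k'}\big(t^{1-\gamma}+2^{-j_0}t\big).$$
Let $L\to\infty$ and then $t\to\infty$.
\end{proof}

\subsection{Strands meet in proportion to their lengths}

A \emph{contact} is an ordered marked pair $(e,e')$ at a vertex outside $Q$, with $e$ and $e'$ on different strands. Let $c(a,b)$ be the number of contacts with $e\in a$ and $e'\in b$. Put $c(a)=\sum_bc(a,b)$ and $\mathcal C=\sum_ac(a)$.

By Corollary~\ref{C:nice}(c) and Proposition~\ref{P:rep}(c), $\mathcal C/L^d$ is bounded away from zero in probability. So is $M/L^d$, because a leg passes through at most $m$ vertices.

\begin{lemma}\label{L:contacts}
In probability as $L\to\infty$, the maximum over all strands of their numbers of wires and particles is $o(L^d)$, and
\begin{equation}\label{product}
\sum_{a,b}\Big|\frac{c(a,b)}{\mathcal C}-\frac{\len(a)\len(b)}{M^2}\Big|\longrightarrow0 .
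\end{equation}
\end{lemma}

\begin{proof}
Call a wire of $\Gamma_Q$ \emph{exceptional} if it has $\len>k$, or is not $k$-nice, or is among the last $k$ wires of its strand. By Corollary~\ref{C:nice} and the bound on the number of strands, both the number and the total length of exceptional wires are negligible. For an admissible $\Gamma$, every wire of $\Gamma$ that is not exceptional lies in
$$U(\Gamma)=E_k(\Gamma)\cap\{\len\le k\}.$$
Corollary~\ref{C:IR}, applied to a multiple of $\varphi=(1+\len)\1_{U(\Gamma_Q)}$, gives $\E\sum_b\varphi(b)^2=o(L^{2d})$. Letting $k\to\infty$ proves the first claim.

Now reveal the loops and the strand $a$ with a given first wire. Put $U_a=U(\Gamma_Q\setminus a)$, and let $\psi_a$ be the indicator of the wires that form a contact with a wire of $a$. The function
$$\varphi_a=L^{-d}\big(\len(U_a)\,\psi_a-\psi_a(U_a)\,\len\big)\1_{U_a}$$
is determined by the revealed information. It is bounded by $C_{\beta,k}$ and has sum zero. Corollary~\ref{C:IR} and the Cauchy--Schwarz inequality give
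$$\E\sum_a\sum_b|\varphi_a(b)|\le C_{\beta,k}(\log L)^CL^{d(1-\gamma)}=o(L^d).$$
Removing the restriction to $U_a$ involves only exceptional wires and the strand $a$ itself. Each wire is in at most one marked pair, so letting $k\to\infty$ we obtain
$$\sum_{a,b}\big|M\,c(a,b)-c(a)\len(b)\big|=o(L^{2d})$$
in probability. Divide by $M\mathcal C$. Summing over $a$ and using $c(a,b)=c(b,a)$ shows that $\sum_b|c(b)/\mathcal C-\len(b)/M|\to0$. These two estimates give \eqref{product}.
\end{proof}

\subsection{Proof of Theorem~\ref{THM}}

Fix $n\ge2$ and sample $n$ independent uniform particles from the $M$ particles on strands. Following the cycles from each sample to the next defines a permutation $\sigma_n\in\mathfrak S_n$. By Lemma~\ref{L:contacts}, the samples lie on distinct strands with probability $1-o(1)$. In that case $\sigma_n$ depends only on $\pi$ and on which strands were sampled.

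Replace the first two samples by the two wires of a uniform contact $(e,e')$. By \eqref{product}, this changes the joint law of $(M,\sigma_n)$ by $o(1)$ in total variation.

Consider the involution $\pi\mapsto\pi\circ(e\,e')$. It exchanges the remainders of two different strands, so it preserves $\Gamma_Q$ and $M$, and $(e,e')$ remains a contact. It replaces $\sigma_n$ by $\sigma_n\circ(1\,2)$. By Proposition~\ref{P:rep}(b), it preserves the law of the sampled configuration up to the ratio of the two values of $\mathcal C$. These values differ by at most twice the number of wires on the two strands, so their ratio tends to one in probability.

Hence the law of $(M,\sigma_n)$ is invariant under right multiplication of $\sigma_n$ by $(1\,2)$, up to $o(1)$. The samples are exchangeable, so the same holds for every transposition. Thus $\sigma_n$ is asymptotically uniform and independent of $M$.

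Kingman's correspondence states that ranked frequencies converge in law, coordinatewise, if and only if the partitions of $n$ independent samples converge in law for every $n$. The cycles of uniform permutations correspond to $\mathrm{PD}(1)$; see \cite[Chapters 2 and 3]{P06}. So the ranked lengths of the cycles through $Q$, divided by $M$, converge to $\mathrm{PD}(1)$, asymptotically independently of $M/L^d$.

A $\mathrm{PD}(1)$ sequence sums to one. Therefore the cycles through $Q$ of length at most $\eps L^d$ have vanishing density as $L\to\infty$ and $\eps\downarrow0$. Together with Lemma~\ref{L:short} this proves (a) and $\E|\Delta_L-M/L^d|\to0$, which gives (b).

For (c), let $B$ be a cell that is good for $\Gamma_Q$. A leg of a loop that starts in $B$ contains at least $m/(2q)$ bonds in $7B$, none of them in $\Gamma_Q$. There are at most $Cm\rho^d$ such bonds, and so at most $C\rho^d=CR^d/r^d$ such legs. A given cell is bad with probability at most $C\beta^{-c}+o(1)$ by Proposition~\ref{P:peierls}, and its particle number has second moment at most $CR^{2d}$ by Lemma~\ref{L:exp}. Hence $\limsup_L L^{-d}\E[N-M]\le Cr^{-d}\le C/\log\beta$. The lower bound on $\E N$ is part of Lemma~\ref{L:density}.\qed

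\section{Networks, roots and connectivity -- Proofs}\label{sec-proofnet}

\subsection{Proofs of Proposition~\ref{P:rep} and Lemma~\ref{L:res}}

\begin{proof}[Proof of Proposition~\ref{P:rep}]
Condition on the unlabelled configuration with the members' pieces erased. Membership and activity do not depend on how these pieces are filled in. Pieces at different sites do not interact, since they lie in different time intervals or are at least $2\eps_0r$ apart. By \eqref{FK}, the $\pi_v$ are therefore independent. The law $p_v$ of $\pi_v$ is proportional to the integral of the Boltzmann factor over confined bridges with the prescribed ends.

A confined bridge between any two of the given end points has mass between $cs^{-d/2}\e^{-Cr^2/s}$ and $Cs^{-d/2}$. The interaction energy of one piece with all other paths is at most $CDs$ in absolute value. Exchanging the ends of two pieces thus gives, for every transposition $\tau$,
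$$p_v(g\circ\tau)\ge\kappa\,p_v(g),\qquad\kappa=\e^{-Cr^{1+d/2}}.$$
By \eqref{scales}, $\kappa^{-1}\lesssim1$.

Let $\mathcal L=\sum_\tau(\tau-1)$ be the generator of stirring. It acts in the same way from the left and from the right, and $|\mathcal L^ip_v|\le(D^2/\kappa)^ip_v$. Put $\eta=\kappa/(4D^2)$ and $p_v'=\e^{-\eta\mathcal L}p_v$. Then $p'_v$ has total mass one and $|p_v'-p_v|\le p_v/2$. So $p_v'$ is a probability law, and $\pi_v$ can be realised as a sample $g_v$ of $p_v'$ followed by stirring. This is (a).

At each $v$, choose a uniform pair $\tau$ of in-wires and mark it with probability $\min\{1,p_v'(g_v\circ\tau)/p_v'(g_v)\}$. The joint weight of $g_v$ and this mark is proportional to $\min\{p'_v(g_v),p'_v(g_v\circ\tau)\}$. This proves (b) and (c).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:res}]
Revealing some trajectories of a stirring reveals only the Poisson clocks of pairs that currently contain one of them. After relabelling by the revealed jumps, the other elements are still stirred for time $\eta$. The event that given closed trajectories are \emph{all} the loops says that they occur and that the rest has no loop. This proves the first assertion.

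Let $\Pi$ be the matrix of $\pi$, with zero rows for wires that end at roots. Before conditioning on the absence of loops, $\E\Pi=P$. We claim that every minor of $\Pi$ has the corresponding minor of $P$ as its expectation.

By independence it suffices to treat one stirring. For a transposition matrix $\tau$, the difference $\tau-I$ has rank one. So on the $i$-th exterior power, $\wedge^i\tau-I$ is the derivation induced by $\tau-I$. Summing over $\tau$ and exponentiating shows that the expectation of $\wedge^i$ of the stirring is $\wedge^i\exp(\eta\sum_\tau(\tau-I))$, as claimed.

It follows that
$$\E\det(I-\Pi)=\det(I-P),\qquad\E\operatorname{adj}(I-\Pi)=\operatorname{adj}(I-P).$$
Now $\det(I-\Pi)=\1\{\text{no loop}\}$, which has positive expectation. The $(e,e')$ entry of the adjugate is
$$\1\{\text{no loop, and $e'$ equals or follows $e$ on a strand}\}+\1\{\text{exactly one loop, containing $e$ and $e'$}\}.$$
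If $e'$ ends at a root, the second term vanishes, which gives (a). The second term is a positive semidefinite kernel. On the event that there is no loop, the quadratic form of the first term is $\frac12\sum_b\varphi(b)^2+\frac12\|\varphi\|_2^2$. This gives (b).

At a vertex of degree $n$, each entry of $P$ is at least $(1-\e^{-\eta n})/n\ge\eta/2$. Since $P$ is doubly stochastic away from the roots,
$$2\langle u,(I-P)u\rangle=\sum_{e,e'}P(e,e')(u(e)-u(e'))^2+\sum_{e^+\text{ a root}}u(e)^2+\sum_{e^-\text{ a root}}u(e)^2 .$$
At a vertex $v$, summing over in-wires $e$ and out-wires $e'$,
$$\sum_{e,e'}(u(e)-u(e'))^2=n\sum_e(u(e)-f(v))^2+n\sum_{e'}(u(e')-f(v))^2 .$$
These identities prove (c).
\end{proof}

\subsection{Proof of Proposition~\ref{P:peierls}}\label{sec-peierls}

Suppose that some edges have been declared \emph{usable}. For a function $f$ on the sites, let $\Ecal(f)$ be the sum of $(f(v)-f(v'))^2$ over the usable edges, and let $\Ecal_S(f)$ be the part within a region $S$. Write $f_t(B)$ for the mean of $f$ over the $\rho^d$ sites of layer $t$ in the cell $B$, and put $f(B)=f_0(B)$.

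If all edges in $7B$ are usable and $B'$ is adjacent to $B$, then
\begin{equation}\label{means}
(f(B)-f(B'))^2\le C\rho^{2-d}\Ecal_{7B}(f),\qquad(f_t(B)-f(B))^2\le Cm\rho^{-d}\Ecal_{7B}(f).
\end{equation}
This follows from the Cauchy--Schwarz inequality along straight paths in space and in time, since neighbouring sites of a layer have a common neighbour in each adjacent layer. Note that $\rho^{2-d}\lesssim\beta^{-3/4}$ and $m\rho^{-d}\lesssim\beta^{-5/4}$.

\medskip
\noindent\textbf{Step 1: Weights.}
Fix adjacent cells $B,B'$, and put $T=\beta^{1/5}$. Layers $2t$ and $2t+1$, with the edges between them, form a \emph{slab}. Any two sites $y,z$ of a slab are joined by a path that advances along the segment $[y,z]$ and stays within distance $C_1r$ of it.

The \emph{lamp} of a slab consists of the sites of its even layer in $B'$. A lamp site $y$ \emph{sees} a site $v$ if they are joined by usable edges of the slab in $\Omega(B)$ that stay within distance $4C_1r$ of $[y,v]$. The \emph{weight} $w(v)\in[0,1]$ is the fraction of the lamp that sees $v$. It increases with the set of usable edges.

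\begin{lemma}\label{L:weights}
Let all edges in $7B'$ be usable. If the sites $v_i$ lie in distinct layers and $\sum_iw(v_i)\le2T$, then
$$\sum_iw(v_i)|f(v_i)|\le2T|f(B')|+C\sqrt{T\,\Ecal_{\Omega(B)}(f)} .$$
\end{lemma}

\begin{proof}
Fix $v$. For each lamp site that sees $v$, choose a self-avoiding path as in the definition. Let $\theta(e)$ be the fraction of the lamp whose path uses the edge $e$. If $e$ is at distance $nr$ from $v$, these lamp sites lie in a cone of aperture $C/(1+n)$, so $\theta(e)\le C(1+n)^{1-d}$. Each path has boundedly many edges at distance between $nr$ and $(n+1)r$ from $v$. Since $d\ge3$,
$$\sum_e\theta(e)^2\le Cw(v)\sum_{n\ge0}(1+n)^{1-d}\le Cw(v).$$
Let $t$ be the even layer of the slab of $v$, and let $\Ecal'$ be the part of $\Ecal_{\Omega(B)}(f)$ in that slab. Summing increments along the paths, and using the Poincar\'e inequality on the lamp, we get
$$w(v)|f(v)-f_t(B')|\le C\sqrt{w(v)\Ecal'}.$$
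Sum over the $v_i$, of which each slab contains at most two. Then apply the Cauchy--Schwarz inequality and the second bound in \eqref{means}.
\end{proof}

\noindent\textbf{Step 2: A bad cell next to a good one.}
In this step $\Gamma$ is admissible, and an edge is usable if it is not blocked. A leg \emph{collects} the weights of the vertices through which it passes.

\begin{lemma}\label{L:frontier}
Let $B'$ be good, and let the adjacent cell $B$ be regular and bad. Then some edge in $(100d-4)B$ carries $k_0$ bonds outside $\Gamma$ whose legs either all collect weight at least $T$ after the bond, or all collect weight at least $T$ before it.
\end{lemma}

\begin{proof}
Call a leg \emph{hidden} if it collects total weight less than $2T$. Put $\Omega_i=(100d-4-4i)B$. If the claim fails, then every blocked edge in $\Omega_0$ carries a bond of a hidden leg. Let $n_i$ be the number of hidden legs that meet $\Omega_i$. By (R1), (R2) and the degree bound, $n_0\le CD\rho^d\le CR^d$.

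Fix a slab, a site $z$ of it within distance $R+r$ of $\Omega_{i+1}$, and a lamp site $y$ that does not see $z$. The path along $[y,z]$ has a first blocked edge. Its near end $v$ is seen by $y$, and a hidden leg that meets $\Omega_i$ passes through $v$. Since $B'$ is good, $|y-v|\ge R$. So for given $y$ and $v$ there are at most $C\rho$ possible sites $z$. It follows that the number of such $z$ with $w(z)<\frac12$ is at most $C\rho\sum_vw(v)$, where $v$ runs over the vertices of the slab on these hidden legs. Summed over all slabs, this is at most $C\rho Tn_i$.

A hidden leg that meets $\Omega_{i+1}$ passes through at least $m/(2q)$ vertices, and at most $4T$ of them have weight $\frac12$ or more. Each vertex has at most $D$ members. Hence
$$n_{i+1}\le\frac{CD\rho T}m\,n_i\lesssim\beta^{-1/20}n_i .$$
As $n_0\le C\beta^{3d/4}$, we get $n_{16d}=0$. So $7B$ contains no blocked edge and $B$ is good, a contradiction.
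\end{proof}

\noindent\textbf{Step 3: The probability estimate.}
For a function $F$ on the good cells, let $\Dcal(F)$ be the sum of $(F(B)-F(B'))^2$ over pairs of adjacent good cells.

Condition on $\Gcal$. Fix pairs of adjacent cells $(B_i,B_i')$, $1\le i\le\nu$, such that the cubes $200dB_i$ are disjoint. For each $i$, fix $k_0$ bonds on one edge in $(100d-4)B_i$. Let $A$ be the set of all these bonds.

Let $\mathfrak E$ be the event that, for some admissible $\Gamma$ disjoint from $A$, the following holds. Each $B_i$ is regular and each $B'_i$ is good. The leg of each $x\in A$ collects weight at least $T$ after $x$, with the weights of its own pair $(B_i,B'_i)$. Finally, with $C_2$ from Lemma~\ref{L:boxes},
\begin{equation}\label{hardy}
\sum_iF(B_i')^2\le C_2\Dcal(F)\qquad\text{for all $F$ that vanish in $B_*$}.
\end{equation}

\begin{lemma}\label{L:prob}
$\P(\mathfrak E\,|\,\Gcal)\le(|A|+1)\beta^{-|A|/22}$.
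\end{lemma}

\begin{proof}
Cut the wires of $A$, and take $Q\cup A$ as roots. On $\mathfrak E$, the strand starting from $x\in A$ is disjoint from $\Gamma$. It ends in $A$, with the possible exception of the last wire of $A$ on the strand removed from $\Gamma_Q$. At the cost of the factor $|A|+1$, we fix the set $A'\subset A$ of the other wires.

Reveal the loops. We shall then reveal the strands from $\lceil|A|/2\rceil$ elements of $A'$, one in each round. Let $A''$ be the elements of $A'$ not yet treated, so that $|A''|\ge|A|/3$.

At the start of a round, call an edge usable if it carries more than $k_0$ uncut bonds of the current residual network. On $\mathfrak E$ this network contains $\Gamma$. So the current weights are at least those of Step 2, and all edges in each $7B'_i$ are usable. Moreover, \eqref{means} and \eqref{hardy} give
\begin{equation}\label{hardy2}
\sum_if(B_i')^2\le\beta^{-1/2}\Ecal(f)\qquad\text{for all $f$ that vanish on $Q$}.
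\end{equation}
The last two properties are determined by the revealed information. If one of them fails, we stop.

For $x\in A''$ belonging to $B_i$, follow its strand through vertices $v_1,v_2,\dots$ as long as these lie in $\Omega(B_i)$, are not roots, and belong to increasing layers. Stop as soon as their weights add up to $T$ or more. We call this segment, including the wire that leaves its last vertex, the \emph{probe} of $x$. Say that $x$ \emph{succeeds} if its probe collects weight at least $T$ and its strand ends in $A$. On $\mathfrak E$, every $x\in A''$ succeeds. We claim that, conditionally on the start of the round,
\begin{equation}\label{round}
\sum_{x\in A''}\P(x\text{ succeeds})\lesssim\beta^{-1/10}|A| .
\end{equation}

Fix $x$. Reveal all other probes, and then the probe of $x$ up to the wire $e_n$ that enters $v_n$. If $w(v_n)>0$, then $v_n$ had degree greater than $k_0$, and at most $k_0-1$ other probes passed through it. So it still has a second in-wire $e_n'$. Let $h$ be the current probability of ending in $A$. By Lemma~\ref{L:res}(a) and (c),
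$$h(e_n')\ge\frac\eta2\sum_{e\colon e^-=v_n}h(e)\ge\frac\eta2\,h(e_n).$$
Let $u$ be the probability of ending in $A$ after \emph{all} probes have been revealed. This function does not depend on $x$. The tower property gives
\begin{equation}\label{tower}
T\,\P(x\text{ succeeds})\le\E\sum_nw(v_n)\1\{\text{the strand of $x$ ends in }A\}\le\frac2\eta\,\E\sum_nw(v_n)u(e_n') .
\end{equation}

By Lemma~\ref{L:res}(a), $\langle u,(I-P)u\rangle\le|A|$. Let $f$ be as in Lemma~\ref{L:res}(c), and let $\Ecal_x$ be the part of the left side of \eqref{energy} that comes from wires with head in $\Omega(B_i)$. Then $\sum_x\Ecal_x\lesssim|A|$. The probes use at most $k_0$ bonds of any edge, so every usable edge retains a bond. Hence $\Ecal_{\Omega(B_i)}(f)\le2\Ecal_x$ and $\Ecal(f)\lesssim|A|$. Lemma~\ref{L:weights} now gives
$$\sum_nw(v_n)u(e'_n)\le2T|f(B_i')|+C\sqrt{T\Ecal_x}.$$
By \eqref{hardy2} and the Cauchy--Schwarz inequality, the sum of the right side over $x$ is $\lesssim(T\beta^{-1/4}+\sqrt T)|A|$. With \eqref{tower}, this proves \eqref{round}.

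In each round we can therefore choose an $x\in A''$ whose conditional success probability is at most $\beta^{-1/11}$, and reveal its strand. The strand determines whether $x$ succeeds, so these bounds multiply.
\end{proof}

\noindent\textbf{Step 4: Summation.}
A regular cell in $B_*$ is good for all admissible $\Gamma$, because each bond near it is a whole strand. So if $B_*$ is bad, it contains the leaves of a binary tree of boxes that are all irregular. A $j$-box contains at most $K^{2d2^j}$ binary trees, and their sets of leaves are thin. By Proposition~\ref{P:reg}, $B_*$ is bad for some $\Gamma$ with probability at most $(K^{2d}/\beta)^{2^{j_0}}$.

Next we bound the probability that a given $j$-box, $j\le j_0$, contains a witness in the sense of Lemma~\ref{L:boxes}(b) for some admissible $\Gamma$. There are at most $C^{2^j}$ choices for the $2^j$ leaves and their good neighbours. The probability that at least half of the leaves are irregular is at most $(2\beta^{-1/2})^{2^j}$.

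Otherwise, we can select $\nu\ge c2^j$ regular leaves that are separated as in Step 3 and satisfy the same alternative in Lemma~\ref{L:frontier}. For each of them there are $\lesssim\beta^{1+d}$ choices of the edge and of the $k_0$ bonds. Lemma~\ref{L:prob} applies to the first alternative. Reversing all wires gives a network of the same kind, so the lemma applies to the second alternative too. Since $k_0=22(d+3)$, the total probability of a witness is at most $\beta^{-c2^j}$ for large $\beta$.

Both assertions now follow from Lemma~\ref{L:boxes}(b). For the first, note that there are at most $K^{dJ}$ boxes of level $j_0$ and that $2^{j_0}\ge J^2$.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{C:IR}]
We may assume that $U$ is not empty. Put $u=(I-P)^{-1}\varphi$ and $\mathcal Q=\langle\varphi,u\rangle=\langle u,(I-P)u\rangle$, and let $f$ be as in Lemma~\ref{L:res}(c). Use the good cells from the definition of $E_k(\Gamma)$. Assign to each $e\in U$ an anchored cell $B_e$ as in that definition.

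Degrees are bounded, so each cell is assigned to at most $C_{\beta,k}$ wires. By \eqref{energy},
$$\sum_{e\in U}(u(e)-f(B_e))^2\le C_{\beta,k}\mathcal Q .$$
The function $F(B)=f(B)$ vanishes in $B_*$, and $\Dcal(F)\le C_\beta\mathcal Q$ by \eqref{means}. Lemma~\ref{L:boxes}(a) gives
$$\mathcal Q=\sum_{e\in U}\varphi(e)u(e)\le C_{\beta,k}\big(|U|^{1-\gamma}+2^{-j_0}|\varphi(U)|\big)\sqrt{\mathcal Q}.$$
Now apply Lemma~\ref{L:res}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:nice}]
Call a cell \emph{$j$-safe} if, for every admissible $\Gamma$, the boxes $B_*$ and $\Lambda$ are good and no bad box of level at least $j$ lies within distance $2K^jR$ of it. By Proposition~\ref{P:peierls}, a given cell fails to be $j$-safe with probability at most $C\beta^{-c2^j}+o(1)$. The wires and particles in such cells are therefore negligible as $j\to\infty$; for particles we use Lemma~\ref{L:exp}. By Lemma~\ref{L:boxes}(c), a curve that starts in or next to a $j$-safe cell and avoids the anchored cells has diameter at most $K^jR$.

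(a) Follow a cycle from a wire whose head is in a $j$-safe cell. Within $C_{\beta,j}$ wires it closes up or enters an anchored cell $B$. In the latter case its next leg lies in $5B$ by (R1), and this leg passes through a vertex by (R2).

(b) The complete legs on a wire, or on a cycle without vertices, meet no regular cell by (R2). If one particle on such a wire or cycle is in a $j$-safe cell, all of them thus lie within distance $K^jR$ of it. The number of particles in that region has bounded second moment.

(c) Take a $j$-box that is disjoint from $B_*$, not adjacent to it, and contains a $j$-safe cell. Suppose that at each vertex near this box all in-wires of $\Gamma_Q$ lie on one strand. The cells of the box that are anchored for $\Gamma_Q$ are connected through good cells, by Lemma~\ref{L:boxes}(a). Hence all bonds of $\Gamma_Q$ in them lie on a single strand $a$. These cells are then bad for $\Gamma_Q\setminus a$. This is impossible: the box contains a cell anchored for $\Gamma_Q\setminus a$, and that cell is also anchored for $\Gamma_Q$. So each such box accounts for a vertex counted in $Y$. Markov's inequality and $j\to\infty$ finish the proof.
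\end{proof}

\subsection{Proof of Proposition~\ref{P:reg}}\label{sec-regular}

The \emph{core} of an edge between layers $t$ and $t+1$ is the cube of side $4\eps_0r$ at the centre of the overlap. Suppose that a leg is in the core at time $t$ and has diameter at most $\eps_0r$ on $[t,t+2]$. Then it gives a bond on this edge, provided both sites are active.

Suppose next that a leg has diameter at most $\eps_0r$ on an interval $I_i=[iq,(i+1)q]\subset[0,m]$. Each of its coordinates comes within $2\eps_0r$ of the grid for at most one of these $q=2d+2$ layers. So it is a member in two consecutive layers, and it contains a bond if the sites are active.

Put $\chi_{x,\lambda}=\e^{-\dist(\cdot,x)/\lambda}$ and $N_t(f)=\sum_if(\omega_i(t))$. If a cell $B$ with centre $x_B$ is not regular, one of the following events occurs.
\begin{enumerate}[(i)]
\item Some site in $200dB$ is inactive; or some core there holds fewer than $cr^d$ legs at its time; or $N_t(\chi_{x,r})>r^{d+1}$ for the centre $x$ of such a core and an integer $t\le m+1$; or $N_t(\chi_{x_B,R})>R^{d+1}$ for $t=0$ or $t=m$.
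\item Event (i) fails, and at least $r^{d-1}$ of the legs in some core in $\Omega(B)$ have diameter greater than $\eps_0r$ on the corresponding interval $[t,t+2]$.
\item Event (i) fails, and so does (R1).
\item Event (i) fails, (R1) holds, and some leg that meets $\Omega(B)$ has diameter greater than $\eps_0r$ on at least half of the intervals $I_i$.
\end{enumerate}
If no cell of $\Acal$ is regular, then one of these events occurs on all of a subset $\Acal'$ with $|\Acal'|\ge c|\Acal|$ whose cubes $400dB$ are disjoint. It therefore suffices to bound the probability of this by $\beta^{-n|\Acal'|}$, for any fixed $n$ and large $\beta$. The choices of sites, cores and times cost only $\beta^{C|\Acal'|}$.

For (i), Lemma~\ref{L:exp} and Markov's inequality give the bound $\e^{-cr^d|\Acal'|}$ if $C_0$ is large. For the averages over $[t,t+s]$ we also use Jensen's inequality and invariance under time shifts. The bound suffices by \eqref{scales}.

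For (ii), pass to at least half of the cells so that the times have equal parity. Apply Lemma~\ref{L:tagged} on the intervals $[t,t+2]$, with $n=1$, $\lambda=r$ and $\lceil r^{d-1}\rceil$ points at the centre of each core. Each selected leg contributes a factor $r^C\e^{-cr}$, so the bound is again $\e^{-cr^d|\Acal'|}$.

For (iii), choose a violating leg for each cell. Since $\Acal'$ is thin, a leg of diameter $\delta\ge R$ is chosen at most $C\delta/R$ times. Keep one cell for each distinct leg. The diameters of these legs add up to at least $cR|\Acal'|$. Apply Lemma~\ref{L:tagged} on $[0,\beta]$ with $n=1$ and $\lambda=R$. The bound is $(\beta^C\e^{-c\beta^{1/4}})^{|\Acal'|}$.

For (iv), the legs are distinct. Apply Lemma~\ref{L:tagged} on $[0,m]$ with $n=m/q$ and $\lambda=R$. The bound is $(\beta^CC^m\e^{-cmr})^{|\Acal'|}$.\qed

\appendix

\section{Good boxes}\label{app-boxes}

Here any set of cells may be declared good. Good boxes and anchored cells are defined as in Section~\ref{sec-net}, and $\Dcal$ as in Section~\ref{sec-peierls}. We write $\Dcal_S$ for the part of $\Dcal(F)$ within $S$.

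\begin{lemma}\label{L:boxes}
There are $K\in\N$, $\gamma\in(0,\frac12)$ and $C_2$, depending only on $d$, such that the following holds whenever $B_*$ is good. Below, $F$ ranges over the functions on good cells that vanish in $B_*$.
\begin{enumerate}[(a)]
\item Let $\Lambda$ be good. For each $F$ there is a number $F_\Lambda$ with $|F_\Lambda|\le C2^{-j_0}\sqrt{\Dcal(F)}$ such that, for every set $U$ of anchored cells,
$$\sum_{B\in U}|F(B)-F_\Lambda|\le C|U|^{1-\gamma}\sqrt{\Dcal(F)} .$$
The anchored cells of any box are connected through good cells of that box.
\item A \emph{witness} in a $j$-box is a binary tree of nested boxes whose $2^j$ leaves are bad cells $B_i$ with good neighbours $B_i'$ satisfying \eqref{hardy}. If $\Lambda$ is bad, some $j_0$-box contains a witness. If $\Lambda$ is good, every maximal bad box contains one.
\item Let $\Lambda$ be good. A chain of touching cells, each contained in a maximal bad box of level less than $j$, has centres spanning a distance less than $K^jR/2$.
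\end{enumerate}
\end{lemma}

\begin{proof}
A rectangular grid in dimension $d\ge3$ with all sides at least two stays connected when two points are removed. For a good box $S$, define $F_S$ recursively as the mean of $F_b$ over its good children $b$. We claim that adjacent good $j$-boxes satisfy
\begin{equation}\label{A1}
(F_S-F_{S'})^2\le4^{-j}\Dcal_{S\cup S'} .
\end{equation}
This is clear for $j=0$. For $j\ge1$, extend $b\mapsto F_b$ to the at most two bad children by copying the value of a good neighbour. Since the bad children can be bypassed locally, this increases the sum of squared increments by at most a constant factor. The Poincar\'e inequality on the double box gives
$$(F_S-F_{S'})^2\le CK^{2-d}\sum_{b\sim b'\text{ good}}(F_b-F_{b'})^2,$$
with $C$ independent of $K$. So \eqref{A1} follows by induction once $K$ is large.

Let $S,S'$ be adjacent $j$-boxes with $S'$ good. Let $b$ be a good child of either, joined to the good children of $S'$ through good children of $S\cup S'$. By \eqref{A1},
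\begin{equation}\label{A2}
|F_b-F_{S'}|\le C2^{-j}\sqrt{\Dcal_{S\cup S'}} .
\end{equation}
If $b$ is a child of $S'$, then $\Dcal_{S'}$ suffices on the right.

(a) Summing \eqref{A2} over the ancestors of $B_*$ bounds $F_\Lambda$. Summing over the ancestors of the cells in $U$ and using the Cauchy--Schwarz inequality gives
$$\sum_{B\in U}|F(B)-F_\Lambda|\le C\sqrt{\Dcal(F)}\sum_j2^{-j}\sqrt{|U|\min\{|U|,K^{dj}\}} .$$
This is the claim, with $\gamma$ defined by $K^{d\gamma}=2$. If any function $F$ has $\Dcal_S=0$, then \eqref{A2} shows that it is constant on the anchored cells of $S$. This is the connectivity statement.

(b) Let $S$ be a bad $j$-box next to a good box $S'$. Consider the cluster of good children of $S\cup S'$ that contains those of $S'$. Some bad child of $S$ is adjacent to it. If $j\le j_0$, at least two are. Indeed, otherwise the outer boundary of the cluster has at most two points, so the cluster contains all other children, and $S$ has only one bad child. Each of these bad children has a good neighbour satisfying \eqref{A2}.

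We first find a bad $j$-box $S$, $j\le j_0$, with a good neighbour $S'$ such that
\begin{equation}\label{A3}
|F_{S'}|\le C2^{-j}\sqrt{\Dcal(F)} .
\end{equation}
If $\Lambda$ is good and $S$ is maximal bad, an adjacent sibling will do. If $\Lambda$ is bad, take the smallest bad ancestor of $B_*$. Starting from its child that contains $B_*$, walk through good children until a bad one is adjacent. Then descend to level $j_0$ as above. The errors in \eqref{A1} and \eqref{A2} are geometric, so \eqref{A3} holds with $j=j_0$.

Now descend from $(S,S')$ to level zero, with two bad children at each step. Write $F(B_i')$ as a telescoping sum along its branch. A node of level $n$ has $2^n$ leaves, and the double boxes of one level overlap boundedly. By \eqref{A2}, \eqref{A3} and Minkowski's inequality,
$$\Big(\sum_iF(B'_i)^2\Big)^{1/2}\le C\Big(2^{-j/2}+\sum_{n=1}^j2^{-n/2}\Big)\sqrt{\Dcal(F)} .$$

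(c) Use induction on $j$; the case $j=0$ is empty. A cube of side $K^{j+1}R$ meets at most $3^d$ boxes of level $j+1$, and hence at most $3^d$ maximal bad $j$-boxes. Between visits to these, the induction hypothesis applies. So within such a cube a chain spans at most $4(3^d+1)K^jR$. For large $K$ it cannot get from the centre to the boundary.
\end{proof}

\section{Estimates for the Bose gas}\label{app-gas}

Throughout this appendix $\beta\ge1$, and constants do not depend on $\beta$ or $L$. Let $N(g)$ be multiplication by $\sum_ig(x_i)$. For $|g|\le\mu/2$, write $H_g=H-N(g)$ and $Z_g=\Tr\e^{-\beta H_g}$, and let $\langle\cdot\rangle_g$ be the Gibbs state. By \eqref{superstable}, in finite volume the particle number has all exponential moments and the kinetic energy is finite.

\begin{lemma}\label{L:density}
For every cube $S$ of side at least $C$, we have $c|S|\le\langle N(\1_S)\rangle_g\le C|S|$.
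\end{lemma}

\begin{proof}
Let $A=a(\phi)$ annihilate a particle in a smooth state $\phi$. Use $t\ge1-y-\e^{-y-t}$ in an eigenbasis of $H_g$, together with $AA^*=A^*A+\|\phi\|^2$. For $y\ge0$ this gives
$$\beta\langle A^*[H_g,A]\rangle_g\ge-y\langle A^*A\rangle_g-\e^{-y}\|\phi\|^2 .$$
Let $S_0$ be a unit cube with maximal expected particle number $n_*$. Take a smooth $\chi\le1$, comparable to $\e^{-\eps\dist(\cdot,S_0)}$, with $|\nabla\chi|\le C\eps\chi$. Apply the inequality to $\phi=L^{-d/2}\chi\e^{\mathrm ip\cdot x}$ with $y=\beta p^2/2$, and sum over all momenta $p$.

Since $\operatorname{Re}\chi^2(-\Delta)=\chi(-\Delta)\chi-|\nabla\chi|^2$, the kinetic energy on the left absorbs the terms $y\langle A^*A\rangle_g$. We are left with
$$\Big\langle\sum_{i\ne j}\chi(x_i)^2V(x_i-x_j)\Big\rangle_g\le C\langle N(\chi^2)\rangle_g+C_\eps .$$
Put $\chi_i=\chi(x_i)$ and $X=\sum_{i,j}\chi_i\chi_j\1\{|x_i-x_j|\le1\}$. Keep each particle independently with probability $\chi_i$ and average \eqref{superstable}. This gives $\sum_{i\ne j}\chi_i\chi_jV(x_i-x_j)\ge aX-bN(\chi)$. Replacing $\chi_i\chi_j$ by $(\chi_i^2+\chi_j^2)/2$ changes the left side by at most $C\eps^2X$. Fixing a small $\eps$, we obtain $cn_*^2\le Cn_*+C$, which is the upper bound.

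For the lower bound, let $\phi$ be a normalised smooth bump with $\|\nabla\phi\|^2\le\mu/4$. The double commutator $\langle[A,[H_g,A^*]]\rangle_g$ is nonnegative. Its one-body part is at most $-\mu/4$. Its direct and exchange parts are each at most $\langle N(|V|*\phi^2)\rangle_g$, the latter by the Cauchy--Schwarz inequality. So this expectation is at least $\mu/8$.
\end{proof}

We use two facts about Schatten norms. The first is H\"older's inequality. Suppose that a functional of the paths is a product over disjoint time intervals $I$, and let $T_I$ be the corresponding Feynman--Kac operators. Then its expectation is at most
\begin{equation}\label{holder}
\prod_I\|T_I\|_{\beta/|I|}\,Z^{-|I|/\beta}.
\end{equation}
Secondly, let $G$ be a sectorial operator whose real part is at least a self-adjoint operator $G_0$, bounded below and with compact resolvent. Then
\begin{equation}\label{cohen}
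\|\e^{-tG}\|_p\le\|\e^{-tG_0}\|_p .
\end{equation}
Indeed, on the $n$-th exterior power, the real part of the generator is at least the sum of the lowest $n$ eigenvalues of $G_0$. So the singular values of $\e^{-tG}$ are weakly log-majorised by those of $\e^{-tG_0}$. We apply \eqref{cohen} for each particle number separately.

\begin{lemma}\label{L:exp}
For integers $0\le t\le\beta-1$, let $f_t$ be Lipschitz with $|f_t|+|\nabla f_t|^2\le\mu/2$, and put $g_t=f_t+|\nabla f_t|^2$. Then
$$\log\E\exp\sum_tN_t(f_t)\le\sum_t\int_0^1\langle N(g_t)\rangle_{\theta g_t}\,\d\theta .$$
In particular, for cubes $S_1,\dots,S_\nu$ of side $\lambda\ge C$ at mutual distances at least $\lambda$, and for any such times $t_i$,
$$\E\,\e^{c\sum_iN_{t_i}(\1_{S_i})}\le\e^{C\nu\lambda^d},\qquad\E\,\e^{-\sum_iN_{t_i}(\1_{S_i})}\le\e^{-c\nu\lambda^d}.$$
The first bound also holds with $\chi_{x_i,\lambda}$ in place of $\1_{S_i}$, where $x_i$ is the centre of $S_i$.
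\end{lemma}

\begin{proof}
Put $a_i=1-(i+1)/n$. By continuity of the paths,
$$N_t(f)=\int_t^{t+1}N_u(f)\,\d u+\lim_{n\to\infty}\sum_{i=0}^{n-1}a_i\big(N_{t+i/n}(f)-N_{t+(i+1)/n}(f)\big).$$
The operator for the $i$-th subinterval is $\e^{a_iN(f)}\e^{-H_f/n}\e^{-a_iN(f)}$. The real part of the conjugated Hamiltonian is $H_f-a_i^2N(|\nabla f|^2)$. So \eqref{holder}, \eqref{cohen} and Fatou's lemma bound the expectation by $\prod_t(Z_{g_t}/Z)^{1/\beta}$. Differentiating $\log Z_{\theta g_t}$ gives the first claim.

The other claims follow from Lemma~\ref{L:density}. For the first, use small multiples of $\chi_{x_i,\lambda}$. For the second, use small negative multiples of Lipschitz bumps supported in $S_i$; their gradient terms contribute only $C\lambda^{d-2}$ each.
\end{proof}

Let $I=[t,t']\subset[0,\beta]$ be divided into $n$ intervals of equal length $\theta$. For a leg $\omega$, let $\Psi(\omega)$ be $\theta^{-1/2}$ times the sum of its diameters on these intervals. Let $\lambda\ge C(1+\sqrt\theta)$. Let $x_1,\dots,x_j$ be points, not necessarily distinct, with at most $\lambda^d$ in any ball of radius $\lambda$. Put $\chi_l=\chi_{x_l,\lambda}$ and
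$$Y_I=\1\{N_t(\chi_l),N_{t'}(\chi_l)\le\lambda^{d+1}\text{ for all }l\}\sum_{\substack{i_1,\dots,i_j\\\text{distinct}}}\prod_{l=1}^j\exp\Big(c\Psi(\omega_{i_l})-\frac{2\dist(\omega_{i_l}(t),x_l)}\lambda\Big).$$

\begin{lemma}\label{L:tagged}
If $c$ is small, then for intervals with disjoint interiors, each with its own points,
$$\E\prod_IY_I\le\prod_I(C^n\lambda^C)^j .$$
\end{lemma}

\begin{proof}
On an interval of length $\theta$, put
$$X=\sum_{i\ge0}4^{-i}\sum_{I'}\sum_{e}\exp\big(e\cdot\delta_{I'}\omega/\sqrt{|I'|}\big).$$
Here $I'$ runs over the dyadic subintervals of generation $i$, the vector $e$ runs over the $2d$ signed coordinate vectors, and $\delta_{I'}\omega$ is the increment of the path lifted to $\R^d$. Then $|\delta_{I'}\omega|\le\sqrt{|I'|}\log(4^iX)$, and chaining gives $\diam\omega\le C\sqrt\theta(1+\log X)$. Hence $\e^{2c\Psi}$ is at most $C^n$ times a convex combination of functionals $\exp\int_I\xi\cdot\d\omega$, where $\xi$ is a step function with $\int_I|\xi|^2\le n$.

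Put $U_l=\dist(\cdot,x_l)/(\beta\lambda)$. Since $\lambda\ge C\sqrt\theta$,
$$\e^{-c\Psi(\omega)-2\dist(\omega(t),x_l)/\lambda}\le\chi_l(\omega(t))^{1/2}\,\e^{-\int_IU_l(\omega(u))\,\d u}\,\chi_l(\omega(t'))^{1/2}.$$
It thus suffices to treat fixed $\xi_1,\dots,\xi_j$ with these weights.

The operator of $I$ then has the form $A^*SA$. Here $A$ applies the cutoff and annihilates $j$ particles with weights $\chi_l^{1/2}$. It maps Fock space into its tensor product with $L^2(\Lambda^j)$, and $\|A\|^2\le\lambda^{(d+1)j}$ because $A^*A$ is at most the cutoff times $\prod_lN(\chi_l)$.

Let $H^{(j)}$ be the Hamiltonian of the gas together with $j$ distinguishable particles, the $l$-th of which also feels the potential $U_l$. The operator $S$ is a finite product of semigroups of $H^{(j)}$ in which the gradient of particle $l$ is shifted by $\xi_l$. The real parts of their generators are $H^{(j)}-\sum_l|\xi_l|^2$. By H\"older's inequality and \eqref{cohen},
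$$\|S\|_{\beta/|I|}\le\e^{nj}\big(\Tr\e^{-\beta H^{(j)}}\big)^{|I|/\beta}.$$
In this trace the distinguishable particles form cycles of length one. So $Z^{-1}\Tr\e^{-\beta H^{(j)}}$ is the expected sum, over $j$-tuples of distinct cycles of length one, of $\prod_l\exp(-\int_0^\beta U_l)$. By Jensen's inequality it is at most $\E\prod_lX_l$, where $X_l=\beta^{-1}\int_0^\beta N_u(\chi_l)\,\d u$.

Finally, $X_l\le\zeta^{-1}\e^{\zeta X_l}$ with $\zeta=c\lambda^{-d}$, and $\zeta\sum_l\chi_l$ is uniformly small. Jensen's inequality and Lemmas~\ref{L:density} and~\ref{L:exp} give $\E\exp(\zeta\sum_lX_l)\le\e^{Cj}$. Now apply \eqref{holder}.
\end{proof}

\end{document}
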